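\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,enumerate}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]
\theoremstyle{remark}\newtheorem{conjecture}{Conjecture}[section]
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ks}{\kappa_{\sigma}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
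\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The Iitaka conjecture for generalized Kodaira dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zhou and Zhu proved that the generalized Kodaira dimension, defined by a pseudoeffective line bundle and the multiplier ideal sheaves of an arbitrary singular metric, is subadditive over a base of general type. We determine all the projective bases over which subadditivity holds. For a base $Y$ with $\kappa(Y)\ge0$, it holds for all K\"ahler fiber spaces and all metrics if and only if no Galois cover of $Y$ has a smooth projective model with a nonzero holomorphic vector field. Over the remaining bases we prove a sharp inequality, which involves a flat twist and a defect coming from a torus action. The proofs use good minimal models in the dimension of the base.
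\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction and background}

By a \textbf{K\"ahler fiber space} we mean a surjective holomorphic map $f:X\to Y$ with connected fibers, where $X$ is a compact K\"ahler manifold. The base $Y$ will always be a projective manifold. We write $F$ for a sufficiently general fiber, that is, a fiber over a point outside a set of measure zero.

\begin{conjecture}[Iitaka]
$\kappa(X)\ge\kappa(F)+\kappa(Y)$.
\end{conjecture}

Kawamata \cite{Ka} deduced the projective case from the existence of good minimal models. In 2026 OpenAI released a proof of the conjecture, together with its orbifold form \cite{O3}, and also of the following statement.

\begin{theorem}[{\cite[Theorem 1.1]{O1}, \cite[Theorems 2.2 and 2.3]{O2}}]\label{gmm}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair with rational boundary. If $K_X+\Delta$ is pseudoeffective, then some $(K_X+\Delta)$-minimal model program ends with a model on which the log canonical divisor is semiample.
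\end{theorem}

Theorem \ref{gmm} is classical in dimension at most three. In higher dimension its proof is so far available only in preprints, and we take it as an input. Our two main theorems use it only in dimension at most $\dim Y$. For $\dim Y\le3$ they therefore do not depend on these preprints.

Let $L$ be a $\Q$-line bundle on $X$ with a singular metric $h_L=e^{-\varphi}$ of semi-positive curvature. We call $(L,h_L)$ \textbf{pseudoeffective}. When $kL$ is a line bundle, put
\begin{equation}
S_k(X)=H^0\big(X,k(K_X+L)\otimes\cI_k(h_L)\big)=\Big\{s\in H^0(X,k(K_X+L)):\int_X|s|^{2/k}e^{-\varphi}<\infty\Big\}.
\end{equation}
The \textbf{generalized Kodaira dimension} $\kappa(X,K_X+L,h_L)$ of Zhou and Zhu \cite{ZZ1} is the order of growth of $\dim S_k(X)$. He and Zhou \cite[Section 4]{HZ} showed that it equals the dimension of the image of the map given by $S_k(X)$, for large and divisible $k$. We call this image the \textbf{generalized Iitaka model}. It is well defined up to birational equivalence. If one adds a fixed sufficiently ample bundle to $k(K_X+L)$, one obtains the generalized numerical Kodaira dimension $\ks(X,K_X+L,h_L)$ of \cite{HZ}.

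The analogue of Iitaka's inequality is
\begin{equation}\label{main}
\kappa(X,K_X+L,h_L)\ \ge\ \kappa(F,K_F+L_F,h_L|_F)+\kappa(Y).
\end{equation}
Two general results about it are known.

\begin{theorem}\label{known}
\begin{enumerate}[a\textup{)}]
\item \textup{(\cite[Theorem 1.1]{ZZ1})} Inequality \eqref{main} holds if $Y$ is of general type.
\item \textup{(\cite[Theorem 1.3]{HZ})} If $X$ is projective, then
$\ks(X,K_X+L,h_L)\ge\ks(F,K_F+L_F,h_L|_F)+\kappa(Y)$.
\end{enumerate}
\end{theorem}

When $h_L$ is the metric of a klt divisor, \eqref{main} is a logarithmic form of the Iitaka conjecture; see \cite{CP,HPS,Wa,O3}. For other metrics it is a different problem, and it does not reduce to the abundance conjecture. It fails for a non-torsion flat bundle on an elliptic curve. For $X=Y$ a Calabi--Yau manifold, it predicts sections for every pseudoeffective line bundle, nef or not. Our aim is to decide exactly when \eqref{main} holds.

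\subsection{Subadditivity of generalized Kodaira dimensions}

\begin{definition}
A projective manifold $Y$ \textbf{has a flat factor} if there are a projective manifold $Y'$ with a nonzero holomorphic vector field and a dominant rational map $Y'\dashrightarrow Y$ such that $\C(Y')/\C(Y)$ is a finite Galois extension.
\end{definition}

\begin{theorem}[\textbf{Main Theorem 1}]\label{thm1}
Let $Y$ be a projective manifold with $\kappa(Y)\ge0$.
\begin{enumerate}[a\textup{)}]
\item If $Y$ has no flat factor, then \eqref{main} holds for every K\"ahler fiber space $f:X\to Y$ and every pseudoeffective $(L,h_L)$.
\item If $Y$ has a flat factor, then for every integer $N$ there are a projective fiber space $f:X\to Y$ and a pseudoeffective $(L,h_L)$ with $h_L$ continuous, such that $F$ is a projective space, $K_F+L_F$ is ample, and
\[
\kappa(X,K_X+L+P,h_L)\le\kappa(F,K_F+L_F,h_L|_F)-N\quad\text{for all }P\in\Pic^0(X)_\Q .
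\]
\end{enumerate}
\end{theorem}

Here and below, elements of $\Pic^0_\Q=\Pic^0\otimes\Q$ carry their flat metrics. No condition is imposed on the fibers or on the singularities of $h_L$ in part a).

\begin{remark}
A manifold of general type has no flat factor, so part a) contains Theorem \ref{known} a). The answer also depends on more than the deformation type of $Y$. By considering the orbits of $\Aut^0(Y')$, one sees that a surface with $\kappa\ge0$ has a flat factor exactly when it is birational to a finite quotient of an abelian surface or has an isotrivial genus one fibration. So \eqref{main} holds over K3 surfaces of Picard number one and over non-isotrivial elliptic surfaces with $\kappa=1$. It fails over Kummer surfaces, although these are simply connected.
\end{remark}

\subsection{Arbitrary bases}

When $Y$ has a flat factor, the failure of \eqref{main} can be bounded. Suppose that $\kappa(F,K_F+L_F,h_L|_F)\ge0$. Let $t(F)$ be the largest integer $t$ such that the generalized Iitaka model of $F$ is birational to a product $\PP^t\times F_0$. Thus $t(F)=0$ unless this model is ruled.

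\begin{theorem}[\textbf{Main Theorem 2}]\label{thm2}
Let $f:X\to Y$ be a K\"ahler fiber space over a projective manifold, and let $(L,h_L)$ be pseudoeffective with $\kappa(F,K_F+L_F,h_L|_F)\ge0$. There is $P\in\Pic^0(Y)_\Q$ such that
\begin{equation}
\kappa(X,K_X+L+f^*P,h_L)\ \ge\ \kappa(F,K_F+L_F,h_L|_F)-t(F)+\kappa(Y).
\end{equation}
In particular the left hand side is at least $\kappa(Y)$.
\end{theorem}

Equality holds for flat projective bundles over an elliptic curve (Remark \ref{sharp}). The proof also shows that the two invariants of \cite{HZ} agree, up to a flat twist, on non-uniruled manifolds. This uses Theorem \ref{gmm} in dimension $\dim X$.

\begin{corollary}\label{cor}
Let $X$ be a non-uniruled projective manifold and let $(L,h_L)$ be pseudoeffective. There is $P\in\Pic^0(X)_\Q$ with
\[
\kappa(X,K_X+L+P,h_L)=\ks(X,K_X+L,h_L)=\ks(X,K_X+L).
\]
For every fiber space $X\to Y$, this number is at least $\ks(F,K_F+L_F,h_L|_F)+\kappa(Y)$.
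\end{corollary}

We do not treat non-projective bases.

The proofs separate a positive direction from a flat direction on $Y$, as Cao and P\u aun \cite{CP} did for abelian varieties. The direct images defined by $S_k(F)$ have pseudoeffective determinants. We find a fibration $Y\dashrightarrow Z$ such that the positivity of these determinants comes from $Z$ and the direct images are unitary flat along the fibers. Finite monodromy gives \eqref{main}. Infinite monodromy produces a flat factor.

To find this fibration we need numerical abundance for $K_Y+N$ with $N$ pseudoeffective (Theorem \ref{good}). For nef $N$ this is the generalised abundance conjecture of Lazi\'c and Peternell \cite{LP}, proved in \cite{O2}. The determinants above are not nef in general, so we include a proof of the version we need. Its Frobenius estimate (Proposition \ref{frob}) adapts the method of \cite[Sections 7--9]{O1} and \cite{O2}, which compares vanishing orders on a variety with jets on a projective bundle over its square. In place of the curves of bounded degree used in \cite{O2}, we construct fibrations (Proposition \ref{collapse}). That construction starts from the differentiation technique of \cite{EKL,AI}.

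Section \ref{s2} collects preliminaries. Section \ref{s3} contains the two estimates on local positivity, and Section \ref{s4} derives Theorem \ref{good} from them. Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor} are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

\subsection{Results from birational geometry}

Divisors have rational coefficients unless they are called integral or Cartier. We write $D\preceq D'$ if $D'-D$ is pseudoeffective. A divisor is \emph{numerically effective} if it is numerically equivalent to an effective divisor. A \emph{fibration} is a surjective morphism with connected fibers between normal projective varieties. A \emph{Calabi--Yau pair} is a projective klt pair $(X,\Delta)$ with $K_X+\Delta\sim_\Q0$. By \cite[Theorem 2.12]{HX}, Theorem \ref{gmm} also holds over a projective base.

We use the following known facts.

\begin{enumerate}[(F1)]
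\item (\cite[Chapters III and V]{Na}, \cite{Bo}) On pseudoeffective classes $\ks$ is monotone for $\preceq$, and $\ks(D)\le\ks(D|_V)+\dim Z$ for a fibration onto $Z$ with very general fiber $V$. If $\ks(D)=0$, then $D\equiv N_\sigma(D)$, the components of $N_\sigma(D)$ are numerically independent, and $[N_\sigma(D)]$ is the only closed positive current in $c_1(D)$.
\item (\cite[Theorem 1.3]{CaP}) Let $(Z,\Theta)$ be a log smooth projective lc pair of dimension $n$ with $K_Z+\Theta$ pseudoeffective. Then $c_1(\mathcal A)\cdot P^{n-1}\le(K_Z+\Theta)\cdot P^{n-1}$ for every subsheaf $\mathcal A\subset\Omega^1_Z$ and every nef $P$.
\item (\cite[Theorem 1.1]{Fu}) If $(Z,\Theta)$ is a projective lc pair, $g:Z\to Y$ is a fibration onto a manifold and $m(K_Z+\Theta)$ is Cartier, then $g_*\cO(m(K_{Z/Y}+\Theta))$ is weakly positive.
\item (\cite[Theorems 0.1 and 0.2]{Am}) Let $(X,\Delta)$ be a Calabi--Yau pair. The base of any fibration of $X$ underlies a Calabi--Yau pair. The Albanese map of $X$ is a fibration, and after an isogeny of $\Alb(X)$ the pair becomes the product of an abelian variety and a Calabi--Yau pair.
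\item (\cite[Theorems B and I, Section 13]{GGK}) Let $\bar V$ be a projective klt variety with $K_{\bar V}\sim_\Q0$, and let $\rho$ be a complex linear representation of $\pi_1(\bar V_{\rm reg})$. There is a finite quasi-\'etale cover $A\times V_0\to\bar V$, with $A$ an abelian variety, on which $\rho$ factors through $\pi_1(A)$.
\end{enumerate}

\begin{lemma}\label{volume}
Given $n$ and $\ell$, there is $v>0$ with the following property. Let $(V,\Delta)$ be a log smooth projective lc pair of dimension at most $n$ with $\ell\Delta$ integral.
\begin{enumerate}[a\textup{)}]
\item If $K_V+\Delta$ is big, then $\vol(K_V+\Delta)\ge v$.
\item If $(V,\Delta)$ is klt, $K_V+\Delta$ is pseudoeffective and $M$ is a big Cartier divisor, then $\vol(K_V+\Delta+M)\ge v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) is \cite[Theorem 1.3]{HMX}. For b), pass to a log resolution and replace $\Delta$ by the positive part of the crepant boundary. We may then write $M\sim_\Q A+E$, where $A$ is general ample, $E\ge0$, and $\Delta+A+E$ has simple normal crossing support. Put $\Theta=\Delta+\frac1{2\ell}(A+\{E\})$. The pair $(V,\Theta)$ is $\frac1{2\ell}$-lc, and
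\[
2\ell(K_V+\Theta)\sim_\Q M':=2\ell(K_V+\Delta)+M-\lfloor E\rfloor
\]
is big and integral. On a minimal model $V'$ of $(V,\Theta)$, which exists by \cite{BCHM}, the transform of $M'$ is nef, big and integral, and $M'\succeq K_{V'}$. Since $V'$ is $\frac1{2\ell}$-lc, \cite[Theorem 1.1]{Bi} shows that a bounded multiple of $M'$ defines a birational map. This bounds $\vol(K_V+\Theta)$ from below, and $K_V+\Theta\preceq K_V+\Delta+M$.
\end{proof}

The next lemma is a rational form of results of Nakayama \cite{Na} and Lehmann \cite{Le}.

\begin{lemma}\label{descent}
Let $g:X\to Y$ be a fibration of projective manifolds with very general fiber $V$, and let $D$ be a pseudoeffective divisor on $X$.
\begin{enumerate}[a\textup{)}]
\item If $\ks(D|_V)=0$, then $D\equiv E_h+E_v$, where $E_h$ is effective and horizontal with $E_h|_V=N_\sigma(D|_V)$, and $E_v$ is vertical.
\item If $D$ is vertical and $A$ is big on $Y$, then $D+g^*A$ is $\Q$-linearly equivalent to an effective divisor.
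\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $T=\sum\lambda_j[E_j]+R$ be the Siu decomposition of a closed positive current in $c_1(D)$. For almost every $V$ we have $T|_V=[N_\sigma(D|_V)]$ by (F1). Fubini's theorem gives $\cI(mR)|_V\subset\cI(mR|_V)$ for all $m$, so $R|_V$ charges no divisor. Hence $R|_V=0$, and the horizontal part $E_h$ of $\sum\lambda_jE_j$ restricts to $N_\sigma(D|_V)$. It is a finite sum with rational coefficients, by (F1).

Let $\omega$ be a K\"ahler form on $X$ and $d=\dim V$. The positive current $T'=T-[E_h]$ is cohomologically trivial on $V$. So over the smooth locus of $g$ its vertical components vanish, and by positivity so do its mixed components. Being closed, it is there the pull-back of $S=g_*(T'\wedge\omega^d)/\int_V\omega^d$, a closed positive current on $Y$. By the support theorem, $T'-g^*S$ is a real combination of vertical prime divisors. The rational class $c_1(D-E_h)$ therefore lies in the real span, and hence in the rational span, of $g^*H^2(Y,\Q)$ and the classes of these divisors. As $g^*$ is an injective morphism of Hodge structures, the part coming from $Y$ is the class of a divisor.

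b) After flattening we may assume that $g$ is equidimensional, with $X$ normal and $Y$ smooth. Write $D=g^*D_Y+E$, where $E\ge0$ omits at least one component over each prime divisor of $Y$. Choose a function $u$ with $dd^cu+[D]\ge0$. It is plurisubharmonic on general fibers, so $u=g^*u_Y$. Looking along the omitted components, we see that $u_Y+\log|s|^2$, with $s$ a local equation of $D_Y$, is locally bounded above outside a set of codimension two. Hence $dd^cu_Y+[D_Y]\ge0$, and $D_Y+A$ is big.
\end{proof}

\subsection{Relative $m$-Bergman metrics and $L^2$ extension}\label{s22}

Let $f:X\to Y$ be a K\"ahler fiber space and let $(L,e^{-\varphi})$ be pseudoeffective. Fix $m\ge2$ such that $r=\dim S_m(X_y)$ is positive for almost all $y$. Put $\|u\|_m=(\int_{X_y}|u|^{2/m}e^{-\varphi})^{m/2}$. A \emph{psh weight} is the weight of a singular metric with semi-positive curvature.

\begin{theorem}\label{analytic}
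\begin{enumerate}[a\textup{)}]
\item \textup{(\cite{BP,PT,ZZ2})} There is a psh weight $\varphi_B$ on $K_{X/Y}+L$ such that $e^{m\varphi_B}=\sup\{|u|^2:\|u\|_m\le1\}$ on general fibers. One has $\int_{X_y}e^{\varphi_B-\varphi}\le r$ for almost all $y$ \textup{(\cite[Lemma 2.7]{ZZ1})}.
\item \textup{(\cite{PT,HPS,DWZZ,Wa})} The $L^2$ metric $|u|_{\cE}^2=\int_{X_y}|u|^2e^{-(m-1)\varphi_B-\varphi}$ on the torsion-free sheaf
\[
\cE=f_*\big(\cO(m(K_{X/Y}+L))\otimes\cI((m-1)\varphi_B+\varphi)\big)
\]
is a singular hermitian metric with semi-positive curvature. In particular $\det\cE$ is pseudoeffective.
\item \textup{(\cite[Theorem 2.8]{De}; cf.\ \cite[Section 3]{HZ})} There are a hermitian line bundle $G$ on $Y$ and a constant $C$ with the following property. If $M$ is a line bundle on $X$ with a psh weight $\chi$ and $y$ is a regular value, then every $u\in H^0(X_y,K_{X_y}+M)$ with $\int_{X_y}|u|^2e^{-\chi}\le1$ extends to a section $\tilde u$ of $K_{X/Y}+M+f^*G$ with $\int_X|\tilde u|^2e^{-\chi}\le C$.
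\end{enumeratealpha@end}
\end{theorem}

By a) and H\"older's inequality, the fiber $\cE_y$ is $S_m(X_y)$ for almost all $y$, and
\begin{equation}\label{compare}
|u|_{\cE}\le\|u\|_m\le r^{(m-1)/2}|u|_{\cE},\qquad |u|^2\le r^{m-1}|u|^2_{\cE}\,e^{m\varphi_B}.
\end{equation}

Part b) of the following lemma is a version with multiplier ideals of \cite[Theorem 3.4]{CP}. It uses the fiber product construction of Viehweg.

\begin{lemma}\label{det}
\begin{enumerate}[a\textup{)}]
\item $e^{\varphi_B-\varphi}\in L^{1+\delta}_{\rm loc}(X)$ for some $\delta>0$.
\item $f^*\det\cE\preceq c(K_{X/Y}+L)+E$ for some $c>0$ and some effective divisor $E$ with $\operatorname{codim}f(E)\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $u_1,\dots,u_N$ be an orthonormal basis of the $L^2$ sections of $m(K_{X/Y}+L)+f^*G$ for the weight $(m-1)\varphi_B+\varphi$. Theorem \ref{analytic} c) and \eqref{compare} give $e^{m\varphi_B}\le C\sum|u_j|^2$. By H\"older's inequality, $|u_j|^{2/m}e^{-\varphi}$ is integrable. Apply the strong openness theorem \cite{GZ} to $u_j$ and the psh function $\varphi+(1-\frac1m)\log|u_j|^2$. It shows that $|u_j|^{2/m}e^{-\varphi}\in L^{1+\delta}_{\rm loc}$.

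b) Put $D=K_{X/Y}+L$. Over a dense Zariski open subset of $Y$, let $X^r$ be the $r$-fold fiber product, with projections $p_i$. For a local frame $v_1,\dots,v_r$ of $\cE$, the determinant $\det(v_j(x_i))$ defines a section $\Det$ of $m\sum p_i^*D-\det\cE$. It is nonzero on general fibers.

Take a small rational $\epsilon>0$. Apply Theorem \ref{analytic} a), on a K\"ahler compactification of $X^r$ and in a divisible degree $k$, to the psh weight $\sum p_i^*\varphi+\epsilon\log|\Det|^2$. For $u\in S_m(X_y)$, the section $(u\boxtimes\cdots\boxtimes u)^{k/m+k\epsilon}$ has finite norm, by a) and H\"older's inequality. So the resulting Bergman weight is not identically $-\infty$ on the diagonal. Its restriction $\chi$ to the diagonal is a psh weight on $r(1+\epsilon m)D-\epsilon f^*\det\cE$ over an open subset of $Y$.

It remains to bound $\chi$ from above. Let $\Omega'\Subset\Omega$ be coordinate balls in $X$. The $L^{2/k}$ extension theorem \cite[Proposition 0.2]{BP} gives
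\[
|u(x)|^{2/k}\le C\int_{X_y\cap\Omega}|u|^{2/k}\qquad(x\in X_y\cap\Omega')
\]
in a frame of $K_{X/Y}$, with $C$ independent of the regular value $y$. Apply this estimate in each of the $r$ variables. The image of $\bigwedge^r\cE\to\det\cE$ defines an ideal $\mathfrak a$ whose cosupport has codimension at least two, and $|\Det|\le C|\mathfrak a|^{-1}$ on $\Omega^r$. We obtain $\chi\le C-\epsilon\log|f^*\mathfrak a|^2$. Let $E_0$ be the divisorial part of $f^*\mathfrak a$. Then $\chi+\epsilon\log|s_{E_0}|^2$ is locally bounded above outside a set of codimension two, so it extends to a psh weight on $X$.
\end{proof}

\section{Local positivity at very general points}\label{s3}

Let $Z$ be a normal projective variety of dimension $n$. For a $\Q$-Cartier divisor $D$, let $\tau(D)$ be the supremum of the multiplicities at a very general point of the effective divisors $D'\sim_\Q D$. If there are none, put $\tau(D)=0$. On big divisors $\tau$ is monotone for $\preceq$, and $\vol(D)\le\tau(D)^n$.

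A big divisor $H$ \emph{has an ample model} if there is a birational contraction $Z\dashrightarrow Z_0$ such that, on a common resolution, $H$ pulls back to $P+E$. Here $P$ is the pull-back of an ample divisor on $Z_0$, and $E\ge0$ is exceptional over $Z_0$. By \cite{BCHM} this holds if $H$ is $\Q$-linearly equivalent to a positive multiple of a klt log canonical divisor. We write $\varepsilon(H)$ for the Seshadri constant of $P$ at a very general point. Thus $\varepsilon(H)^n\le\vol(H)$.

Let $C$ be the intersection of $n-1$ very general members of $|\ell P|$, with $\ell$ large and divisible. It misses the divisors that are exceptional over $Z_0$, in particular those exceptional over $Z$. By \cite{Fl}, restriction to $C$ preserves the maximal slope $\mu_{\max}$ of a given sheaf.

We fix a countable algebraically closed field $k_0\subset\C$ over which the data are defined. A point is \emph{generic} if it lies on no proper subvariety defined over $k_0$. Any two generic points are conjugate under $\Aut(\C/k_0)$.

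\subsection{Small Seshadri constants and fibrations}

Let $P$ be big and let $z$ be generic. For $s>0$, let $B_s(z)$ be the intersection of the supports of all effective $D\sim_\Q P$ with $\mult_zD>s$.

\begin{lemma}[cf.\ \cite{EKL,AI}]\label{diff}
If $T$ is a component of $B_s(z)$ through $z$, then $\mult_TD\ge\mult_zD-s$ for every effective $D\sim_\Q P$.
\end{lemma}

\begin{proof}
Write $mD=\operatorname{div}\sigma$ and $j=\ord_z\sigma$. As $z$ is generic, $\sigma$ belongs to a holomorphic family $\sigma_u$, for $u$ near $z$, with $\ord_u\sigma_u\ge j$. Likewise $T$ belongs to a family $T_u\ni u$ with $T_u\subset B_s(u)$ for generic $u$. The section $\partial_u^\alpha\sigma_u$ has order at least $j-|\alpha|$ at $u$. So it vanishes on $T_u$ when $|\alpha|<j-sm$. The total space of the $T_u$ dominates $Z$, so the $u$-directions span its normal space at a general point. Hence $(u,x)\mapsto\sigma_u(x)$ vanishes to order at least $j-sm$ along this total space. Now restrict to $u=z$.
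\end{proof}

\begin{lemma}\label{gap}
Let $P$ be semiample and big, $0<\eta<1$, $0<w\le\tau(P)$ and $c=(3^{-n}\eta)^n$. Suppose that $\varepsilon(P)<cw$. Then there are $a\in[cw,w]$ and a rational fibration of $Z$ whose fiber $V$ through a generic point has dimension $0<d<n$ and satisfies:
\begin{enumerate}[a\textup{)}]
\item $\tau(P|_V)\le\eta a$;
\item $\mult_VD\ge a$ for some effective $D\sim_\Q P$;
\item $P^{d+1}\cdot W\ge a\,P^d\cdot V$ for every subvariety $W\supset V$ of dimension $d+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a generic point $z$ and a curve $\Gamma\ni z$ with $P\cdot\Gamma<cw\mult_z\Gamma$. Put $a_i=(3^{-n}\eta)^iw$ and $V_0=Z$. We construct fibers $V_0\supsetneq V_1\supsetneq\cdots\supset\Gamma$ of rational fibrations defined over $k_0$, and stop as soon as $\tau(P|_{V_i})\le\eta a_i$.

Suppose that $\tau(P|_{V_i})>\eta a_i$. The point $z$ is generic in $V_i$ over the field of definition of $V_i$. Form the sets $B_s(z)$ on the normalization of $V_i$, for $s=3^{-j}\eta a_i$ with $0\le j\le n$. They are proper subsets, and they contain $\Gamma$ because $s\ge a_{i+1}\ge cw$. So there is $s\ge a_{i+1}$ such that $B_s(z)$ and $B_{3s}(z)$ have the same dimension at $z$.

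Let $T$ be a component of $B_s(z)$ through $z$ of this dimension. It is also a component of $B_{3s}(z)$. For a very general $z'\in T$, Lemma \ref{diff} gives
\[
B_s(z')\subset B_{2s}(z')\subset B_{3s}(z).
\]
Near $z'$ the last set is $T$, and the first has dimension $\dim T$. So all three equal $T$ near $z'$. By conjugation, $B_s(z)=B_{2s}(z)=T$ near $z$ as well. Thus $T$ is canonically attached to $z$, and the same subvariety is attached to its very general points. Its Chow point is a rational function of $z$, and this function has $T$ as a fiber. Put $V_{i+1}=T$. By Lemma \ref{diff}, near $z$ it is cut out in $V_i$ by divisors $D\sim_\Q P|_{V_i}$ with $\mult_{V_{i+1}}D\ge s\ge a_{i+1}$.

The process stops at some $V=V_i$ with $1\le i<n$. Put $a=a_i$. Then a) holds, and the first step gives b). For c), take the largest $j$ with $W\subset V_j$. One of the divisors cutting out $V_{j+1}$ does not contain $W$. Its intersection with $W$ contains $V$ with coefficient at least $a$, and $P$ is nef.
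\end{proof}

For a log resolution $\pi:Z'\to Z$ of a pair $(Z,\Theta)$, we write $\Theta'$ for the strict transform of $\Theta$ plus the reduced exceptional divisor.

\begin{proposition}\label{collapse}
Given $n$ and $\eta>0$, there is $c>0$ with the following property. Let $(Z,\Theta)$ be a projective lc pair of dimension $n$ with $K_Z+\Theta$ pseudoeffective. Let $H$ be a big divisor with an ample model, and suppose that
\[
0<w\le\tau(H),\qquad w(K_Z+\Theta)\preceq H,\qquad\varepsilon(H)<cw.
\]
Then there are a log resolution $\pi:Z'\to Z$ and a fibration $g:Z'\to Y$ onto a manifold, with $0<\dim Y<n$, whose very general fiber $V$ satisfies
\begin{enumerate}[a\textup{)}]
\item $\tau(K_V+\Theta'|_V)\le\eta$;
\item $\mult_VD\ge cw$ for some effective $D\sim_\Q\pi^*H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{gap} to the semiample part $P$ of $H$, with $\eta_0=\min(\eta,1)/(9n^3)$ in place of $\eta$. This gives $c$, $a$, the fibration, and b). Choose a flat model $g^\flat:Z^\flat\to Y$, with $Y$ smooth and $Z^\flat$ integral and dominating $Z_0$. Let $Z'$ be a log resolution dominating $Z^\flat$, and let $C\subset Z'$ be a complete intersection curve as above. Put
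\[
\alpha=(K_{Z'}+\Theta')\cdot C,\qquad\beta=-g^*K_Y\cdot C.
\]
Then $0\le\alpha\le P\cdot C/w$. The main point is the inequality
\begin{equation}\label{key}
(K_{Z'/Y}+\Theta')\cdot C=\alpha+\beta\le\frac{8n^2}{a}\,P\cdot C .
\end{equation}
It is clear if $\beta\le\alpha$. In Steps 1 and 2 we assume $\beta>\alpha$.

\emph{Step 1.} Consider the divisor class $B=g^\flat_*(P^{d+1})/(P^d\cdot V)$ on $Y$. By flatness, for a curve $R\to Y$ we have
\[
B\cdot R=\frac{P^{d+1}\cdot(Z^\flat\times_YR)}{P^d\cdot V}.
\]
So $B$ is nef, and Lemma \ref{gap} c) gives $B\cdot R\ge a$ for every curve $R$ through a generic point. By the theorem of Miyaoka and Mori \cite[II.5.8]{Ko}, through a generic point on $g(C)$ there is a rational curve of $B$-degree at most $2\dim Y\,(g^*B\cdot C)/\beta$. Hence
\begin{equation}\label{mm}
a\beta\le2n\,g^*B\cdot C .
\end{equation}

\emph{Step 2.} Let $\cF\subset T_{Z'}$ be the foliation defined by $g$. It is regular along $C$. Its conormal sheaf contains $g^*\Omega^1_Y$. Applying (F2) to the preimage in $\Omega^1_{Z'}$ of a subsheaf of $\cF^*$, we get
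\begin{equation}\label{slope}
\mu_{\max}(\cF^*|_C)\le\alpha+\beta .
\end{equation}
Take a rational $\lambda$ with $0<\lambda<(g^*B\cdot C)/(d+1)$ and a point $c_0\in C$. On the integral variety $Z_C=C\times_YZ^\flat$, the divisor $P-\lambda c_0$ is big by Siu's inequality \cite[Theorem 2.2.15]{La}. Let $\sigma$ be a nonzero section of $m(P-\lambda c_0)$.

The germs of the leaves of $\cF$ through the points of $C$ form a smooth germ $\Lambda\subset C\times Z'$ along the diagonal copy of $C$. The normal bundle of $C$ in $\Lambda$ is $\cF|_C$, and $\Lambda$ maps to $Z_C$. Let $j$ be the order along $C$ of the pull-back of $\sigma$ to $\Lambda$. This is the order of $\sigma$ on a very general fiber $V$ at a generic point, so $j\le m\eta_0a$ by Lemma \ref{gap} a). The leading term is a nonzero section of $S^j\cF^*\otimes\cO_C(mP-m\lambda c_0)$. By \eqref{slope}, $\lambda\le P\cdot C+\eta_0a(\alpha+\beta)$. Therefore
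\[
g^*B\cdot C\le n\big(P\cdot C+\eta_0a(\alpha+\beta)\big).
\]
Together with \eqref{mm} this gives $\alpha+\beta\le2\beta\le\frac{4n^2}aP\cdot C+\frac12(\alpha+\beta)$, which proves \eqref{key}.

\emph{Step 3.} Let $z\in V$ be generic and let $0\ne u\in H^0(V,m(K_V+\Theta'|_V))$. Fix an ample $A$ on $Y$ and a small rational $\delta>0$. By (F3), some power $u^k$ extends to a section of
\[
km\,(K_{Z'/Y}+\Theta'+\delta g^*A+E),
\]
where $E\ge0$ and $\operatorname{codim}g(E)\ge2$. Such an $E$ is exceptional over $Z^\flat$, so $E\cdot C=0$. Let $kmP'$ be the moving part of this linear system, on a model where it is free. By \eqref{key} we have $P'\cdot P^{n-1}<9n^2P^n/a$ when $\delta$ is small. Siu's inequality shows that $(9n^3/a)P-P'$ is big. Since $z$ is not a base point,
\[
\frac{\ord_zu}m\le\tau(P'|_V)\le\frac{9n^3}a\,\tau(P|_V)\le\eta .\qedhere
\]
\end{proof}

\subsection{A Frobenius estimate}\label{s32}

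Let $(X,\Delta)$ be a $\Q$-factorial Calabi--Yau pair of dimension $n\ge1$ and let $L$ be a pseudoeffective Cartier divisor. Subscripts $1,2$ denote pull-backs from the two factors of $X\times X$. Let $\varpi:Z\to X\times X$ be the $\PP^1$-bundle of $\cO\oplus\cO(L_1-L_2)$. Label its two disjoint sections so that $T_\infty-T_0\sim\varpi^*(L_1-L_2)$, and let $u$ be the fiber coordinate vanishing on $T_0$. The pair $(Z,\Theta)$, where
\[
\Theta=\varpi^*(\Delta_1+\Delta_2)+T_0+T_\infty,
\]
is plt, and $K_Z+\Theta\sim_\Q0$.

Let $b$ be a positive integer and let $H$ be big with $H\succeq2bL$. Put $H_Z=\varpi^*(H_1+H_2)+b(T_0+T_\infty)$. For divisible $k$,
\begin{equation}\label{weights}
H^0(Z,kH_Z)=\bigoplus_{|j|\le kb}H^0(X,kH+jL)\otimes H^0(X,kH-jL)\,u^j .
\end{equation}
For $|s|\le b$ we have $\frac12H\preceq H+sL\preceq\frac32H$. Hence
\begin{equation}\label{volZ}
\vol(H_Z)=(2n+1)\int_{-b}^b\vol\big(H_1+H_2+s(L_1-L_2)\big)\,ds\ge2b\vol(H/2)^2 .
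\end{equation}
Moreover $H_Z$ is $\Q$-linearly equivalent to the pull-back of a big divisor plus $2bT_0$, and also to such a pull-back plus $2bT_\infty$. So its augmented base locus contains neither $T_0$ nor $T_\infty$. It follows that $\Theta+\delta H_Z$ is $\Q$-linearly equivalent to a klt boundary for small $\delta>0$. Thus $H_Z$ has an ample model. So does $H$.

\begin{proposition}\label{frob}
If $\tau(H)\le1$, then $\varepsilon(H_Z)\le100n$.
\end{proposition}

\begin{proof}
Suppose not. Then for some $k_1$, the space \eqref{weights} with $k=k_1$ separates $100nk_1$-jets at a generic point $z=(x,y,u_0)$.

\emph{Step 1: data in characteristic zero.} Let $X'$ be a log resolution of $(X,\Delta)$ dominating the ample model of $H$. Then $K_{X'}+\Delta'$ is $\Q$-linearly equivalent to an effective divisor $E_0$ that is exceptional over $X$. Let $P$ be the semiample part of $H$, so $P^n\le\tau(H)^n\le1$. Fix a smooth flag cut out by general members of $|\ell P|$ and ending with a curve $C$. We have $H\cdot C=P\cdot C$, and (F2) gives $\mu_{\max}(\Omega^1_{X'}|_C)\le0$. So the $\Q$-twist of $T_{X'}|_C$ by $\frac1{25n}P$ is ample.

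Put $\tilde H=H+25E_0$, so that $\tau(\tilde H)\le1$. If $E_x$ is the exceptional divisor of the blow-up at $x$, then $\tilde H-2E_x$ is not pseudoeffective. By \cite{BDPP} there is a complete intersection class $\gamma$ of very ample divisors on a higher model with
\begin{equation}\label{gamma}
0<\tilde H\cdot\gamma<2E_x\cdot\gamma .
\end{equation}
Reduce all these data, including the sections that separate jets, to an algebraically closed field of large characteristic $p$. Intersection numbers, ampleness and the separation of jets are preserved.

Choose a multiple $k$ of $k_1$ with $p/25\le k\le p/20$. Let $\mathrm{Fr}$ be the absolute Frobenius of $X'$, and put
\[
\mathcal B=\mathrm{Fr}_*\cO(kH),\qquad\rho=p^{2n}=\rk(\mathcal B\boxtimes\mathcal B).
\]

\emph{Step 2: $h^0(\mathcal B\otimes\mathcal B)\le\rho/2$.} By the projection formula this number is $h^0(\mathrm{Fr}^*\mathcal B\otimes\cO(kH))$. The bundle $\mathrm{Fr}^*\mathcal B$ has a filtration with quotients $\cO(kH)\otimes T^j$ for $0\le j\le n(p-1)$. Here $T^j\subset(\Omega^1_{X'})^{\otimes j}$ is the truncated symmetric power \cite[Theorem 3.7]{Su}. This also gives
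\begin{equation}\label{c1}
c_1(\mathcal B)\equiv p^{n-1}\big(kH+\tfrac{p-1}2K_{X'}\big).
\end{equation}
Tensor products of nef bundles are nef in every characteristic \cite{Ba}. Hence $\cO(2kH)\otimes T^j$ has maximal slope at most $3kP\cdot C$ on $C$. Filter its sections by their orders of vanishing along the flag. Each order is at most $3k/\ell$, and the leading term is a section on $C$. So
\[
h^0(\cO(2kH)\otimes T^j)\le\rk T^j\cdot(3k/\ell+1)^{n-1}(3k\ell^{n-1}P^n+1).
\]
The ranks add up to $p^n$. Thus $h^0(\mathcal B\otimes\mathcal B)\le p^n\big((3k)^n+O(p^{n-1})\big)\le\rho/2$.

\emph{Step 3: a determinant.} Products of our sections separate $100nk$-jets at $z$, and $100nk\ge(2n+1)p$. So the right hand side of \eqref{weights}, formed in characteristic $p$, maps onto
\[
\cO_z/\mathfrak m_z^{[p]}=\big(\cO_{(x,y)}/\mathfrak m^{[p]}\big)[u]/(u^p-u_0^p).
\]
Take the part of degree zero modulo $p$ in $u$. Since $H^0(kH+piL)=H^0(\mathcal B\otimes\cO(iL))$, we find that the spaces
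\[
H^0(\mathcal B\otimes\cO(iL))\otimes H^0(\mathcal B\otimes\cO(-iL)),\qquad|i|\le kb/p,
\]
span the fiber of $\mathcal B\boxtimes\mathcal B$ at $(x,y)$, in local frames of $L$. Choose $\rho$ elements of these spaces that give a basis of the fiber. Their determinant is a nonzero element
\[
\sigma\in H^0(D_+)\otimes H^0(D_-),\qquad D_\pm=p^n\det\mathcal B\pm IL,\quad|I|\le\rho b/20 .
\]
On the diagonal of $X'\times X'$ the twists by $L$ cancel, and each chosen element becomes a global section of $\mathcal B\otimes\mathcal B$. By Step 2 the matrix has rank at most $\rho/2$ at $(x,x)$. Hence $\ord_{(x,x)}\sigma\ge\rho/2$.

On the other hand, in characteristic zero we have $0\preceq2bL\preceq H\preceq\tilde H$ and $K_{X'}\preceq E_0\preceq\tilde H/25$. The corresponding inequalities for degrees on $\gamma$ persist, so \eqref{c1} gives
\[
D_\pm\cdot\gamma\le\rho\big(\tfrac1{20}+\tfrac1{50}+\tfrac1{40}\big)\tilde H\cdot\gamma<\tfrac\rho{10}\tilde H\cdot\gamma .
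\]
Effective divisors have nonnegative degree on $\gamma$. By \eqref{gamma}, every nonzero section of $D_\pm$ has order less than $\rho/5$ at $x$. So $\ord_{(x,x)}\sigma<2\rho/5$, a contradiction.
\end{proof}

\section{Pseudoeffective twists of the canonical bundle}\label{s4}

\subsection{Calabi--Yau pairs}

\begin{proposition}\label{criterion}
Let $(X,\Delta)$ be a $\Q$-factorial Calabi--Yau pair with $H^1(X,\cO_X)=0$. Let $L$ be a pseudoeffective Cartier divisor that is not big. Then there is an effective integral divisor $G$ such that $L+G$ is not big, and either $h^0(G)\ge2$ or $G\succeq L$.
\end{proposition}

\begin{proof}
Suppose not. Then:
\begin{enumerate}[(i)]
\item $L+G$ is big whenever $h^0(G)\ge2$;
\item every effective integral $G\succeq L$ is big.
\end{enumerate}
Let $n=\dim X$. Fix an ample $A$, and put $H_t=L+tA$ for rational $t\in(0,1]$. Fix $\ell$ such that $\ell\Delta$ is integral and all log discrepancies $a_E$ of $(X,\Delta)$ exceed $1/\ell$.

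\emph{Step 1: $\varepsilon(H_t)\ge c_1\tau(H_t)$ with $c_1>0$ independent of $t$.} Choose effective $D_t\sim_\Q H_t$. On a fixed log resolution they have bounded degree, hence bounded multiplicities. So there is a rational $\delta\in(0,\frac12]$ such that $(X,\Delta+2\delta D_t)$ is klt and $\delta\tau(H_t)\le1$ for all $t$. Apply Proposition \ref{collapse} to $\Theta=\Delta+\delta D_t$, $H=H_t$ and $w=\tau(H_t)$. It suffices to bound $\tau(K_V+\Theta'|_V)$ from below, independently of $t$ and of the fibration $g:X'\to Y$.

Let $\Delta^\circ$ be the strict transform of $\Delta$ plus $1-1/\ell$ times the reduced exceptional divisor. Summing over the exceptional divisors, we have
\[
K_{X'}+\Delta^\circ\sim_\Q\sum(a_E-1/\ell)E,\qquad K_{X'}+\Theta'\succeq\delta\pi^*L+\tfrac12\sum a_EE\succeq\delta(K_{X'}+\Delta^\circ+\pi^*L).
\]
Let $G$ be the push-forward to $X$ of the pull-back of a general very ample divisor on $Y$. Then $\pi^*G$ restricts to $V$ as a combination of the divisors $E|_V$. By (i), the Cartier divisor $M=(\ell(K_{X'}+\Delta^\circ)+\pi^*L)|_V$ is big. Lemma \ref{volume} b) bounds $\vol(K_V+\Delta^\circ|_V+M)$ from below. This divisor is $\preceq\frac{\ell+1}\delta(K_V+\Theta'|_V)$, which gives the required bound.

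\emph{Step 2: rescaling.} As $L$ is not big, $\vol(H_t)\to0$. By Step 1, $\vol(H_t)\ge c_1^n\tau(H_t)^n$, so $\tau(H_t)\to0$. Let $H$ be a rational multiple of $H_t$ with $\frac12\le\tau(H)\le1$. Then $\vol(H)\ge(c_1/2)^n$. For any given $b$, we have $H\succeq2bL$ once $t$ is small.

\emph{Step 3: the bundle $Z$.} Use the notation of Section \ref{s32}. By Lemma \ref{volume} a), we can choose $\eta>0$ such that $\tau(K_V+\Theta_V)>\eta$ for every log smooth lc pair of log general type with $0<\dim V\le2n$ and $\ell\Theta_V$ integral. Let $c$ be the constant of Proposition \ref{collapse} for $2n+1$ and $\eta$. Put $w=101n/c$. By \eqref{volZ} we can choose first $b$ and then $t$ so that $\tau(H_Z)\ge w$. Proposition \ref{frob} gives $\varepsilon(H_Z)<cw$. So Proposition \ref{collapse} yields a fibration $g:Z'\to Y$ for which $K_V+\Theta'|_V$ is not big, and a divisor $D\sim_\Q\pi^*H_Z$ with $\mult_VD\ge101n$.

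Let $M$ be the push-forward to $Z$ of the pull-back of a general very ample divisor on $Y$. Since $H^1(X,\cO_X)=0$, every divisor class on $X\times X$ is a sum of classes from the factors. So $Z$ is $\Q$-factorial and
\[
M\sim eT_\infty+\varpi^*(G'_1+G''_2)
\]
for some $e\ge0$ and integral divisors $G',G''$ on $X$. As $(Z,\Theta)$ is plt, $K_{Z'}+\Theta'$ is $\Q$-linearly equivalent to a positive combination of all the exceptional divisors. If $M$ were big, $K_V+\Theta'|_V$ would therefore be big. So $M$ is not big.

Suppose that $e>0$. Since $M$ contains neither $T_0$ nor $T_\infty$, the coefficients of $u^0$ and $u^e$ in its equation are nonzero. So the classes $G'$, $G'+eL$, $G''$ and $G''-eL$ are effective. By (ii), $G'+eL$ and $G''$ are big. Hence so are $G'+\frac e2L$ and $G''-\frac e2L$. But then
\[
M\sim_\Q\tfrac e2(T_0+T_\infty)+\varpi^*\big((G'+\tfrac e2L)_1+(G''-\tfrac e2L)_2\big)
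\]
is big, a contradiction.

So $e=0$, and $V$ contains the fiber of $\varpi$ over a generic point $(x,y)$. Write $kD=\operatorname{div}\sum\sigma_ju^j$ as in \eqref{weights}. Every $\sigma_j$ vanishes to order at least $101nk$ at $(x,y)$. But a nonzero $\sigma_j$ has order at most $2k\,\tau(\frac32H)\le3k$ there. This is again a contradiction.
\end{proof}

\begin{lemma}\label{relative}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair and let $f:X\to Y$ be a fibration with $K_X+\Delta\sim_{\Q,Y}0$. Let $L$ be pseudoeffective, and numerically effective on very general fibers. Then there are $L'\equiv L$ and an $L'$-minimal model program $X\dashrightarrow X_1$ over $Y$, ending with a fibration $g:X_1\to W$ over $Y$. The transform of $L'$ is $\Q$-linearly equivalent to $g^*L_W$, where $L_W$ is pseudoeffective and ample over $Y$.
\end{lemma}

\begin{proof}
It suffices to find $L'\equiv L$ whose restriction to a very general fiber $F$ is $\Q$-linearly equivalent to an effective divisor. Indeed, then $L'\sim_{\Q,Y}G'\ge0$, and Theorem \ref{gmm} applies to $(X,\Delta+\epsilon G')$ over $Y$.

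The effective divisors in the fibers of $f$ form countably many families. Taking a multisection of a suitable family, we obtain $G\ge0$ on $X$ with $G|_F\equiv L|_F$. Theorem \ref{gmm} for $(X,\Delta+\epsilon G)$ over $Y$ gives a resolution $\pi:X'\to X$ and a fibration $g':X'\to W'$ of manifolds over $Y$ with
\[
\pi^*G\sim_\Q g'^*G_{W'}+E .
\]
Here $G_{W'}$ is big over $Y$, $E\ge0$, and on the general fiber $V$ of $g'$ we have $\ks(E|_V)=0$. Thus $E|_V=N_\sigma(\pi^*L|_V)$. By Lemma \ref{descent} a), $\pi^*(L-G)$ is numerically equivalent to a divisor $J$ that is vertical for $g'$. On a general fiber of $X'\to Y$, the divisor $J$ is numerically trivial. By Lemma \ref{descent} b), $J+g'^*G_{W'}$ is $\Q$-linearly equivalent to an effective divisor on this fiber. Take $L'=G+\pi_*J$.
\end{proof}

\begin{theorem}\label{cy}
A pseudoeffective $\Q$-Cartier divisor $L$ on a Calabi--Yau pair $(X,\Delta)$ is numerically effective.
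\end{theorem}

\begin{proof}
We use induction on $n=\dim X$.

Suppose first that $H^1(X,\cO_X)\ne0$. Pass to a finite \'etale cover of maximal irregularity; taking norms shows that this is harmless. By (F4) we may assume $X=X_0\times A$, where $A$ is an abelian variety of positive dimension and $H^1(X_0,\cO)=0$. Then $L$ is a sum of pseudoeffective divisors from the two factors. The first is numerically effective by induction. The second is, because $A$ is an abelian variety.

Now let $H^1(X,\cO_X)=0$. We may assume that $X$ is $\Q$-factorial and that $L$ is Cartier and not big. Take $G$ as in Proposition \ref{criterion}, and apply Theorem \ref{gmm} to $(X,\Delta+\epsilon G)$. If $\kappa(G)=0$, then $\ks(G)=0$ and $L\preceq G$. So $L\equiv N_\sigma(L)$, which has rational coefficients by (F1), and we are done.

Otherwise the good minimal model has a fibration onto a variety $Y$ of positive dimension. The program is crepant for $K_X+\Delta$, so the contracted divisors can be extracted again \cite[Corollary 1.4.3]{BCHM}. Replacing $X$ by a small modification, we get a fibration $f:X\to Y$ with $G\succeq f^*A$ for an ample $A$. On a very general fiber, $L$ is numerically effective by induction. It is not big there, since otherwise $L+f^*A$, and so $L+G$, would be big. Hence Lemma \ref{relative} applies and gives $\dim W<n$. By (F4) and induction, $L_W$ is numerically effective. So is $L$.
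\end{proof}

\subsection{The fibration attached to a twisted canonical class}

\begin{theorem}\label{good}
Let $Y$ be a projective manifold, and suppose that $K_Y$ and $N$ are pseudoeffective. There are a birational morphism $\pi:Y'\to Y$, a fibration $g:Y'\to Z$ of projective manifolds with very general fiber $V$, and an ample divisor $A$ on $Z$, such that
\[
\pi^*(K_Y+N)\succeq g^*A,\qquad\ks\big(\pi^*(K_Y+N)|_V\big)=0 .
\]
\end{theorem}

\begin{proof}
Run a minimal model program $Y\dashrightarrow Y_0$ such that $K_{Y_0}\sim_\Q f^*A_0$, for a fibration $f:Y_0\to Z_0$ and an ample $A_0$. By Theorem \ref{cy}, Lemma \ref{relative} applies to the transform of $N$. It gives $Y_0\dashrightarrow Y_1\to W\to Z_0$ and a divisor $N_W$.

For small rational $\delta>0$, all the steps of $Y\dashrightarrow Y_1$ are negative for $K_Y+\delta N$. So on a common resolution, $K_Y+\delta N$ is numerically equivalent to the pull-back of $A_0+\delta N_W$ plus an effective divisor that is exceptional over $Y_1$. The divisor $A_0+\delta N_W$ on $W$ is big, because $N_W$ is pseudoeffective and ample over $Z_0$. Taking for $Z$ a resolution of $W$, we obtain the assertion for $K_Y+\delta N$. It follows for $K_Y+N$, since
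\[
K_Y+\delta N\preceq K_Y+N\preceq\delta^{-1}(K_Y+\delta N).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{s5}

\subsection{The lower bounds}\label{s51}

We prove Theorem \ref{thm1} a) and Theorem \ref{thm2} together. Write $\kappa_F=\kappa(F,K_F+L_F,h_L|_F)$. We may assume $\kappa_F\ge0$ and $\kappa(Y)\ge0$. The statements are unchanged if we modify $X$ and $Y$ bimeromorphically and pull back $(L,h_L)$. Fix a nonzero $\omega\in H^0(Y,m_0K_Y)$. By Theorem \ref{analytic} a), $K_X+L\succeq f^*K_Y\succeq0$.

\emph{Step 1: the choice of a fibration of $Y$.} Call a rational fibration $g:Y\dashrightarrow Z$ \emph{admissible} if, on suitable smooth models, $K_X+L\succeq(g\circ f)^*A$ for some ample divisor $A$ on $Z$. The map to a point is admissible. Choose an admissible $g$ with $\dim Z$ maximal. We may assume that $g$ is a morphism, and we put $\phi=g\circ f$. Let $V=g^{-1}(z)$ denote a very general fiber.

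By flattening, we may also assume that every prime divisor $E\subset X$ with $\operatorname{codim}f(E)\ge2$ is exceptional over the original total space. Such an $E$ occurs in the relative canonical divisor of the modification. Therefore
\begin{equation}\label{exc}
E\preceq K_X+L .
\end{equation}

We claim that for every pseudoeffective divisor $N$ on $Y$,
\begin{equation}\label{rigid}
f^*N\preceq c(K_X+L)\text{ for some }c>0\quad\Longrightarrow\quad\ks\big((K_Y+N)|_V\big)=0 .
\end{equation}
Indeed, apply Theorem \ref{good} to $K_Y+N+g^*A$. The resulting fibration is admissible. Its general fibers are contracted by $g$, because $g^*A$ has numerical dimension zero on them. By maximality the two fibrations coincide, which proves \eqref{rigid}. Taking $N=0$ and using (F1), we get
\begin{equation}\label{dimZ}
\kappa(Y)\le\dim Z .
\end{equation}

\emph{Step 2: a perturbation of $L$.} Choose $m_1$ such that $S_{m_1}(F)$ defines the generalized Iitaka model of $F$, and let $\varphi_B$ be the corresponding Bergman weight. Let $\psi_0$ be a psh weight on $K_X+L$ whose curvature dominates the pull-back of a K\"ahler form on $Z$. For small $\theta>0$ put
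\[
\psi=(1-\theta)\big(\varphi_B+\tfrac1{m_0}f^*\log|\omega|^2\big)+\theta\psi_0 .
\]
By Lemma \ref{det} a) and H\"older's inequality, $\int_Xe^{\psi-\varphi}<\infty$. After shrinking $A$, we have $dd^c\psi\ge\phi^*dd^c\varphi_A$ for a smooth psh weight $\varphi_A$ on $A$. For a small rational $\eta>0$ define
\[
L'=L+\eta(K_X+L-\phi^*A),\qquad\varphi'=\varphi+\eta(\psi-\phi^*\varphi_A).
\]
Then $\varphi'$ is a psh weight on $L'$, and
\begin{equation}\label{perturb}
K_X+L'=(1+\eta)(K_X+L)-\eta\,\phi^*A .
\end{equation}
H\"older's inequality gives, both on $X$ and on almost every fiber,
\begin{equation}\label{holder}
\int|s|^{2/k}e^{-\varphi'}<\infty\quad\Longrightarrow\quad\int|s|^{2/(k(1+\eta))}e^{-\varphi}<\infty .
\end{equation}
Conversely, $e^{\varphi_B-\varphi-\eta\psi}$ is locally integrable for small $\eta$. So on almost every fiber, products of elements of $S_{m_1}(F)$ of suitable degree satisfy the condition on the left. Hence $(L',\varphi')$ and $(L,\varphi)$ have the same generalized Iitaka model on $F$.

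From now on we apply Section \ref{s22} to $(L',\varphi')$. Choose a degree $m$ whose sections define this model. Let $\cE$, $r$ and $\varphi'_B$ be the corresponding sheaf, rank and Bergman weight. Let $\cE^+$ be the sheaf in degree $jm$, where $j$ is so large that the image of $X_y$ in $\PP(\cE_y)$ is cut out by equations of degree $j$.

\emph{Step 3: flatness along $V$.} By Lemma \ref{det} b), \eqref{exc} and \eqref{perturb}, the implication \eqref{rigid} applies to $N=\det\cE+\det\cE^+$. Let $E_h$ be the divisor given by Lemma \ref{descent} a) for $K_Y+N$. Let $\Sigma\subset Y$ be the set where $\cE$ or $\cE^+$ is not locally free; it has codimension at least two. Fix $z$ outside a suitable set of measure zero, and put
\[
U=V\setminus(\Supp E_h\cup\Sigma).
\]
By (F1), the restrictions to $V$ of the curvature currents of $\det\cE$ and $\det\cE^+$ and of $\frac1{m_0}[\operatorname{div}\omega]$ add up to $[E_h|_V]$. So both determinants are flat on $U$. A singular hermitian metric with semi-positive curvature and flat determinant is smooth and flat \cite[Section 2 and Theorem 5.2]{CP}. Thus $\cE|_U$ and $\cE^+|_U$ are unitary flat. For a sufficiently general $y\in U$, let
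\[
\rho:\pi_1(U)\to GL(\cE_y)
\]
be the monodromy, and let $\mathbb G$ be the Zariski closure of its image.

For small $\epsilon>0$, the divisor $K_V+\epsilon E_h|_V$ has numerical dimension zero. It is $\Q$-linearly equivalent to an effective divisor with the same support as $E_h|_V$. Its good minimal model $\bar V$ is therefore obtained by contracting exactly the components of $E_h|_V$, and $K_{\bar V}\sim_\Q0$. So $U$ and $\bar V_{\rm reg}$ are isomorphic in codimension one and have the same fundamental group. In particular, every connected finite \'etale cover of $U$ has a smooth projective model of Kodaira dimension zero. By (F5) there is such a cover $U'$, with a smooth compactification $V'\to V$, on which
\begin{equation}\label{split}
\cE|_{U'}\simeq(Q_1\oplus\cdots\oplus Q_r)|_{U'},\qquad Q_i\in\Pic^0(V'),
\end{equation}
as unitary flat bundles. Hence the identity component $\mathbb G^0$ is a torus.

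By \eqref{compare} and H\"older's inequality, the multiplication map $S^j\cE\to\cE^+$ has bounded norm on $U$. This norm is plurisubharmonic, hence constant, so the map is parallel. It follows that $\mathbb G$ preserves the image of $X_y$ in $\PP(\cE_y)$. Equivalently, $\mathbb G$ acts on the graded domain $R=\bigoplus R_k$ generated by $R_1=\cE_y$. We have $\dim\operatorname{Proj}R=\kappa_F$. Let $t$ be the dimension of the image of $\mathbb G^0$ in $\Aut(\operatorname{Proj}R)$. A variety with a faithful action of a $t$-dimensional torus is birational to a product with $\PP^t$. So $t\le t(F)$.

\emph{Step 4: sections on $X_z=\phi^{-1}(z)$.} For large and divisible $k$, the space
\[
R'_k=(R_{kr}\otimes\det\cE_y^{-k})^{\mathbb G}
\]
defines a map of $X_y$ whose image has dimension $\kappa_F-t$. To see this, take a basis $e_1,\dots,e_r$ of eigenvectors for $\mathbb G^0$. The field of $\mathbb G^0$-invariant rational functions on $\operatorname{Proj}R$ is generated by finitely many Laurent monomials in the $e_i$, of degree zero and weight zero. Multiplied by $(e_1\cdots e_r)^k$, they become elements of $R_{kr}$ of weight $\det^k$. Taking invariants under the finite group $\mathbb G/\mathbb G^0$ does not change the dimension. Since $\mathbb G$ is reductive, each element of $R'_k$ comes from a parallel section $\xi$ of $S^{kr}\cE\otimes\det\cE^{-k}$ on $U$.

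By Lemma \ref{descent} a), there is $P'\in\Pic^0(Y)_\Q$, independent of $z$, with
\[
(\det\cE+rmP')|_V\sim_\Q N_\sigma(\det\cE|_V).
\]
The corresponding section $\sigma$ of $k(\det\cE+rmP')|_V$ has constant norm, since its divisor is its curvature current. Put $\ell=krm$. The product $\xi\sigma$ defines a section $s$ of $\ell(K_{X/Y}+L'+f^*P')$ on $f^{-1}(U)$, and \eqref{compare} gives
\begin{equation}\label{bounded}
|s|^2\le Ce^{\ell\varphi'_B}.
\end{equation}
As $\varphi'_B$ is locally bounded above, $s$ extends holomorphically to $X_z$.

If $\mathbb G$ is finite, we use $R_{kr}^{\mathbb G}$ in place of $R'_k$ and omit $\sigma$. In that case the same conclusions hold with $t=0$ and $P'=0$.

\emph{Step 5: extension to $X$.} Put $\chi=\varphi'_B+\frac1{m_0}f^*\log|\omega|^2$. This is a psh weight on $K_X+L'$, and $\int_Xe^{\chi-\varphi'}<\infty$ by Theorem \ref{analytic} a). By \eqref{bounded} and Fubini's theorem, $s\cdot f^*\omega^{\ell/m_0}$ is $L^2$ on $X_z$ for the weight $(\ell-1)\chi+\varphi'$. Theorem \ref{analytic} c), applied to $\phi$, extends it to an $L^2$ section
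\[
\tilde s\in H^0\big(X,\ell(K_X+L'+f^*P')+\phi^*G_Z\big),
\]
where the line bundle $G_Z$ depends only on $Z$. H\"older's inequality gives $\int_X|\tilde s|^{2/\ell}e^{-\varphi'}<\infty$.

Take $\ell$ so large and divisible that $\ell\eta A-G_Z$ is very ample, and put $P=P'/(1+\eta)$. By \eqref{perturb} and \eqref{holder}, the products of the sections $\tilde s$ with $\phi^*H^0(Z,\ell\eta A-G_Z)$ lie in
\[
H^0\big(X,\ell(1+\eta)(K_X+L+f^*P)\otimes\cI_{\ell(1+\eta)}(h_L)\big).
\]
The map they define determines $\phi$, and it has generic rank at least $\kappa_F-t$ on $X_z$. Hence
\begin{equation}\label{final}
\kappa(X,K_X+L+f^*P,h_L)\ge\kappa_F-t+\dim Z .
\end{equation}
With \eqref{dimZ}, this proves Theorem \ref{thm2}. If $\mathbb G$ is finite, it proves \eqref{main}. The next step therefore completes the proof of Theorem \ref{thm1} a).

\emph{Step 6: if $\mathbb G$ is infinite, then $Y$ has a flat factor.} In this case some summand in \eqref{split}, say $Q_1$, is not torsion. Local sections of $\cE^*$ have locally bounded norm. So the maps from the pull-back of $\cE^*$ to the $Q_i^{-1}$ extend holomorphically from $U'$ to $V'$, and the splitting \eqref{split} is algebraic.

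Since $z$ is very general, the cover $V'\to V$ and the splitting spread out over a variety dominating $Z$. Cut this variety down, through the given point, to one that is generically finite over $Z$. We obtain a generically finite morphism $\nu:Y'\to Y$ of projective manifolds and a fibration $Y'\to Z'$. Its very general fiber, again called $V'$, is as in \eqref{split}, with $Q_1$ not torsion. After blowing up $Y'$ away from the general $U'$, we also obtain an invertible subsheaf $M$ of $\nu^*(\cE^*)/\text{torsion}$ that restricts to $Q_1^{-1}$ on $U'$.

The metric of $\cE^*$ has semi-negative curvature, so $-M$ is pseudoeffective. We have $-M|_{V'}\sim Q_1+E'$ with $E'$ supported on $V'\setminus U'$. Every effective divisor supported there has numerical dimension zero. By (F1), $\ks(-M|_{V'})=0$ and $E'=N_\sigma(-M|_{V'})$. Lemma \ref{descent} a) now shows that $Q_1$ is the restriction of an element of $\Pic^0(Y')_\Q$. Consequently $V'\to\Alb(Y')$ is not constant.

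Replace $Y'$ by a smooth model of its Galois closure over $Y$, and $Y'\to Z'$ by the Stein factorization of $Y'\to Z$. The map $V'\to\Alb(Y')$ is still not constant. The new $V'$ is still birational to an \'etale cover of $U$, so $\kappa(V')=0$. Take a good minimal model of $Y'$ over $Z'$. Let $\mathcal A$ be the identity component of the automorphism group of its generic fiber. This fiber is not uniruled, so $\mathcal A$ is an abelian variety over $\C(Z')$. By the splitting in (F4) and averaging over the deck group, all translation invariant vector fields on the Albanese variety of this fiber lift to the fiber. So $\mathcal A$ maps onto this Albanese variety.

The induced homomorphism $\mathcal A\to\Alb(Y')_{\C(Z')}$ is therefore nonzero. Its image is an abelian subvariety of a constant abelian variety, so it comes from an abelian variety $A_0\ne0$ over $\C$. By Poincar\'e's reducibility theorem, there is a homomorphism $(A_0)_{\C(Z')}\to\mathcal A$ with finite kernel. Hence $A_0$ acts nontrivially on a variety birational to $Y'$. An equivariant smooth projective model of this variety has a nonzero holomorphic vector field. So $Y$ has a flat factor. \qed

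\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{BDPP} and Theorem \ref{gmm} we have $\kappa(X)\ge0$. Run the argument above with $Y=X$ and $f$ the identity. Taking $N=L$ in \eqref{rigid} gives $\ks(X,K_X+L)\le\dim Z$. With \eqref{final} we obtain
\[
\dim Z\le\kappa(X,K_X+L+P,h_L)\le\ks(X,K_X+L,h_L)\le\ks(X,K_X+L)\le\dim Z .
\]
The second inequality holds because a sufficiently ample line bundle has a nonzero section after every twist by $\Pic^0(X)$. The last assertion follows from Theorem \ref{known} b).
\end{proof}

\subsection{Bases with a flat factor}

\begin{proof}[Proof of Theorem \ref{thm1} b)]
Let $Y'\dashrightarrow Y$ be as in the definition, with Galois group $\Gamma$. Since $\kappa(Y')\ge0$, the group $A=\Aut^0(Y')$ is a nonzero abelian variety. By the theorem of Nishi and Matsumura, an orbit map $A\to Y'$ induces a surjection $\Pic^0(Y')\to\Pic^0(A)$. We may assume $N>0$. Put $N'=N+\dim Y$, and choose $Q_1,\dots,Q_{N'}\in\Pic^0(Y')$ whose images in $\Pic^0(A)$ are linearly independent over $\mathbb Z$.

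Let $Y''$ be a smooth projective model of $Y'$ on which $\Gamma$ acts biregularly and which maps to $Y$. On $Y''$ consider the $\Gamma$-linearized unitary flat bundle
\[
\mathcal V=\cO\oplus\bigoplus_{\gamma\in\Gamma}\bigoplus_{i=1}^{N'}\gamma^*Q_i ,
\]
and let $r$ be its rank. On $X''=\PP(\mathcal V)$, the line bundle $L''=\cO(1)-K_{X''/Y''}$ has a smooth $\Gamma$-invariant metric with semi-positive curvature. It descends to a $\Q$-line bundle on $X''/\Gamma$ with a continuous metric of semi-positive curvature. Let $X$ be a resolution of $X''/\Gamma$ that is an isomorphism over the smooth locus, and let $(L,h_L)$ be the pull-back. The general fiber of $X\to Y$ is $F=\PP^{r-1}$, and $K_F+L_F=\cO(1)$. So $\kappa(F,K_F+L_F,h_L|_F)=r-1$.

Every $P\in\Pic^0(X)_\Q$ comes from $Y$. For divisible $k$, pulling back pluricanonical forms gives an injection
\[
H^0(X,k(K_X+L+P))\hookrightarrow H^0\big(Y',S^k\mathcal V\otimes\cO(k(K_{Y'}+P))\big).
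\]
The right hand side is a direct sum indexed by monomials of degree $k$. The bundle $K_{Y'}$ is $A$-linearized, so its pull-back to $A$ is trivial. Hence a monomial can contribute only if its image in $\Pic^0(A)$ equals that of $-kP$. This condition and the degree determine the exponents of $\cO,Q_1,\dots,Q_{N'}$ from the other exponents. So at most $(k+1)^{r-1-N'}$ monomials contribute, and each contributes $O(k^{\dim Y})$ sections, uniformly. Therefore
\[
\kappa(X,K_X+L+P,h_L)\le r-1-N'+\dim Y=r-1-N .\qedhere
\]
\end{proof}

\begin{remark}\label{sharp}
Let $Y=Y'$ be an elliptic curve in this construction. Then at most one monomial contributes, and it contributes at most one section. So $\kappa(X,K_X+L+f^*P,h_L)\le0$ for every $P$, while $\kappa(F,K_F+L_F,h_L|_F)=t(F)=r-1$. Thus the bound in Theorem \ref{thm2} is attained for every value of $t(F)$.
\end{remark}

\end{document}
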